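\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bw}{\mathbf{w}}
\title{Curvature blow-up for uniformly timelike minimal submanifolds with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We consider timelike minimal submanifolds of Minkowski space, and construct solutions which start from smooth data, remain uniformly timelike, and become singular at one point. The singularity forms by concentration of a stationary solution, at a length scale which can be any smooth decreasing function vanishing to infinite order at the blow-up time. In $\R^{1+3}$, we obtain relativistic membranes whose catenoidal neck closes while their total curvature stays bounded. In codimension three, we obtain graphs over $\R^4$, with smooth compactly supported data, whose first derivatives stay in a compact subset of the region of hyperbolicity while their second derivatives blow up. Thus the continuation principle proposed by Majda for totally linearly degenerate systems does not hold for all smooth data. The proof adapts an idea of Pillai, in which the length scale is prescribed and the radiation is determined from the inner expansion.
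\end{abstract}

\tableofcontents

\section{Introduction}
We consider immersions $X$ of a $(1+n)$-dimensional manifold $M$ into Minkowski space $\R^{1+D}$ whose induced metric is Lorentzian and whose mean curvature vanishes, namely
\begin{equation}\label{min}\Box_M X=0.\end{equation}
For $n=2$, $D=3$, this describes a relativistic membrane. If $M$ is the graph of a map $u$ from $\R^{1+n}$ to $\R^{D-n}$, and $\eta$ is the Minkowski metric, then \eqref{min} is the quasilinear wave system
\begin{equation}\label{graph} g^{\alpha\beta}\partial_\alpha\partial_\beta u=0,\qquad g_{\alpha\beta}=\eta_{\alpha\beta}+\partial_\alpha u\cdot\partial_\beta u.\end{equation}
We write $M_t$ for the time slices of $M$, $v$ for their normal velocity, and $\II$ for their second fundamental form. The energy $\int_{M_t}(1-|v|^2)^{-1/2}$ is formally conserved, and we call $M$ \emph{uniformly timelike} if $\sup|v|<1$. Dilations map solutions to solutions and preserve the $L^n(M_t)$ norm of $\II$. Every minimal submanifold of Euclidean space gives a stationary solution.

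In the singularities of strings studied in \cite{nt}, \cite{jno}, and in the self-similar singularities of membranes described in \cite{eh}, \cite{ehhs}, the induced metric degenerates. This work is about the following two questions.
\begin{enumerate}
\item Can a smooth membrane in $\R^{1+3}$ become singular while it remains uniformly timelike?
\item Can a smooth solution to \eqref{graph} become singular while $\partial u$ remains in a compact subset of the region of hyperbolicity?
\end{enumerate}
The second question is a case of a conjecture of Majda \cite{majda}. It predicts that smooth solutions of a totally linearly degenerate system typically persist for as long as they stay in a compact subset of the state space. The system \eqref{graph} and the Born--Infeld equations are basic examples of such systems, see \cite{brenier}, \cite{duan}, and Remark 3 below. We answer both questions affirmatively. To our knowledge, both were open.

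The closest earlier work is that of Bahouri, Marachli, and Perelman \cite{bmp}. They constructed hypersurfaces in $\R^{1+8}$, of finite regularity, which concentrate a minimal hypersurface asymptotic to the Simons cone at the scale $|t|^{1+\nu}$, for large irrational $\nu$. Our result applies in every dimension $n\geq2$, includes Lipschitz graphs, and has $C^\infty$ data.

We use three classes of symmetric submanifolds. In each of them, a point $(r,z)$ of the plane represents an orbit in $\R^D$, whose volume is proportional to a function $V(r,z)$. Let $\cH(\xi_1,\xi_2)=(|\xi_1|^2-|\xi_2|^2,2\xi_1\overline{\xi_2})$ be the Hopf map from $\mathbb{C}^2=\R^4$ to $\R^3$, and let $p,q\geq1$.
\[
\begin{array}{c|c|c|l|c|c|c}
 & n & D & \text{orbit} & V & \kappa & k\\ \hline
\text{(I)} & \geq2 & n+1 & \{(r\omega,z):\omega\in S^{n-1}\} & r^{n-1} & 1 & 0\\
\text{(II)} & 4 & 7 & \{(r\omega,z\cH(\omega)):\omega\in S^3\} & r(r^2+4z^2) & 0 & \sqrt5/2\\
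\text{(III)} & p+q+1 & n+1 & \{(r\omega,z\omega'):\omega\in S^p,\ \omega'\in S^q\} & r^pz^q & 0 & \sqrt{q/p}
\end{array}
\]
Given functions $\lambda(t)$ and $f(t,x)$, we let $M_t$ be the union of the orbits over the curve
\begin{equation}\label{Ydef} Y(t,x)=(r,z)=\big(x+\kappa(\lambda(t)-f(t,x)),\,f(t,x)\big),\qquad x\geq0.\end{equation}
In case (I), we add the mirror image in $\{z=0\}$.

Each class contains a stationary solution $\Sigma$, given by $\lambda=1$ and $f=F(x)$, which is asymptotic to the cone $z=kr$ (see Lemma \ref{soliton}). In case (I), $\Sigma$ is the catenoid. In case (II), it is the entire graph of Ding and Yuan \cite{dy}, which resolves the cone of Lawson and Osserman \cite{lo}. In case (III), it is a smooth hypersurface of the kind studied in \cite{bdg}, \cite{alencar}. We refer to $\Sigma$ as the soliton.

We can now define the admissible length scales. Let $\Lambda$ be the set of nonnegative $\lambda\in C^\infty((-1,1))$ such that $\lambda(t)>0$ for $t<0$, $\lambda(0)=0$, and
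\begin{equation}\label{adm}|\lambda^{(j)}(t)|\leq C_{j,\epsilon}\,\lambda(t)^{1-\epsilon},\qquad j\geq1,\quad 0<\epsilon<1,\quad |t|\leq\tfrac12.\end{equation}
\emph{Remark} (Monotone functions are admissible). Suppose that $\lambda$ is smooth, nonincreasing, positive for $t<0$, and zero for $t\geq0$. Its supremum on $[t,\infty)$ is $\lambda(t)$. The Landau--Kolmogorov inequality on this half-line gives $|\lambda^{(j)}(t)|\leq C_{j,l}\lambda(t)^{1-j/l}$ for every $l>j$ and $|t|\leq\frac12$. Therefore $\lambda\in\Lambda$.

Our main result is the following.
\begin{theorem}\label{main} Let $\lambda\in\Lambda$. In each of the cases (I), (II), (III), there exist $\tau,x_0>0$ and a function $f$ on $[-\tau,\tau]\times[0,\infty)$ such that the set $M$ defined by \eqref{Ydef} has the following properties.
\begin{enumerate}
\item[(a)] Away from the points $(t,0)\in\R^{1+D}$ with $\lambda(t)=0$, $M$ is a $C^\infty$ immersed solution to \eqref{min} with $|v|\leq\frac12$. In particular, $M_t$ is smooth and complete for $-\tau\leq t<0$.
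\item[(b)] Outside a fixed ball, $M_t$ is a fixed pair of parallel hyperplanes in case (I), the plane $\R^4\times\{0\}$ in case (II), and the cone $z=kr$ in case (III).
\item[(c)] For $0<x\leq x_0$, all $l,j\geq0$, and all $\epsilon>0$,
\begin{equation}\label{decomp} f(t,x)=\lambda(t)F\Big(\frac{x}{\lambda(t)}\Big)+h(t,x),\qquad |\partial_t^l(x\partial_x)^jh(t,x)|\leq C_{l,j,\epsilon}\,x^{2-\epsilon},\end{equation}
where the first term means $kx$ when $\lambda(t)=0$.
\item[(d)] As $t\uparrow0$, $\lambda(t)^{-1}M_t$ converges to $\Sigma$ locally in $C^1$, and $\sup_{M_t}|\II|\geq c\lambda(t)^{-1}$ for some $c>0$.
\end{enumerate}
\end{theorem}
Cases (I) and (II) answer the two questions above.
\begin{corollary}\label{membrane} For each $\lambda\in\Lambda$, there is a smooth, uniformly timelike, immersed membrane in $[-\tau,0)\times\R^3$, flat outside a bounded set, whose neck at time $t$ is a circle of radius $\lambda(t)$, and which satisfies
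$$\sup_{-\tau\leq t<0}\int_{M_t}|\II|^2<\infty.$$
If $\lambda(t)=0$ for $t\geq0$, it continues for $0\leq t\leq\tau$ as the union of two smooth graphs solving \eqref{graph}, which are tangent at the origin.
\end{corollary}
\begin{corollary}\label{lip} For each $\lambda\in\Lambda$, there is a solution $u\in C^\infty([-\tau,0)\times\R^4;\R^3)$ to \eqref{graph}, supported in a fixed ball, such that
$$\sup|\nabla u|<\infty,\qquad \sup|\partial_tu|\leq\tfrac12,\qquad \nabla^2u(t,0)=\lambda(t)^{-1}\nabla^2\cH.$$
Moreover, $\partial_t^lu$ is bounded for every $l$.
\end{corollary}

\noindent\emph{Remark 1}. The class $\Lambda$ contains functions equal, for small $t<0$, to $e^{-\log^2|t|}$, $e^{1/t}$, $\exp(-e^{-1/t})$, or the oscillating function $e^{1/t}(2+\sin(t^{-3}))$. It also contains functions which tend to zero faster than any given positive continuous function on $(-1,0)$. So there is no upper bound on the rate at which the curvature blows up.\\
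\\
\emph{Remark 2}. Let $K\subset[0,\frac12]$ be any closed set containing $0$, and let $d_K$ be a regularized distance to $K$, so that $|d_K^{(j)}|\leq C_jd_K^{1-j}$ off $K$. Then $\lambda=e^{-1/d_K}\in\Lambda$. In cases (II) and (III), \eqref{decomp} shows that $M_t$ has a conical point whenever $t\in K$. The singular set of $M$ is therefore exactly $(K\cap[0,\tau])\times\{0\}$. A Riemannian analogue, for suitably chosen smooth ambient metrics, is due to Simon \cite{simon}, who also uses a scale function vanishing to infinite order on $K$.\\
\\
\emph{Remark 3}. We recall why \eqref{graph}, as a first order system for $\partial u$, is totally linearly degenerate. Apart from the constant speed zero, its characteristic covectors $\zeta$ are those for which $g$ is degenerate on $\ker\zeta$. The corresponding eigenvectors are $\zeta\otimes e$, $e\in\R^{D-n}$. Adding such a term to $\partial u$ does not change $g$ on $\ker\zeta$, so each speed is constant along its eigenvectors. In Corollary \ref{lip}, we have $g_{00}\leq-\frac34$, and the spatial part of $g$ is bounded and at least the identity. Hence $\partial u$ stays in a compact subset of the region of hyperbolicity, and Majda's principle fails for these data. Entire Lipschitz minimal graphs are affine when $n\leq3$ or the codimension is one (see \cite{fc}, \cite{moser}), so our mechanism gives no such example in those cases.\\
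\\
\emph{Remark 4}. We do not prove that these singularities are stable, and we make no claim about generic data. In case (I), we do not prove that the two sheets $z=\pm f$ are disjoint far from the neck.\\

The idea on which this work is based comes from Pillai \cite{pillai}, who constructed global solutions to the quintic wave equation on $\R^{1+3}$ with a soliton of prescribed length scale. There, the scale is chosen first, the corrections near the origin are found by solving ordinary differential equations in the radius, and the radiation is chosen to match them. Earlier constructions with polynomial scales are in \cite{kst}, \cite{dk}, and \cite{bmp} follows the approach of \cite{kst}. We combine the idea of \cite{pillai} with two classical tools. One is to exchange the roles of space and time in one space dimension, as in control theory (see \cite{zuazua}). The other is to correct a formal solution by a term vanishing to infinite order, as for Fuchsian equations (see \cite{rendall}).

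We also mention some works on the global behavior of solutions to \eqref{min}. Small perturbations of planes are global by \cite{brendle}, \cite{lindblad}, \cite{aai}. The catenoid has an unstable mode, and its stability modulo this mode was studied in \cite{kl}, \cite{dksw}, \cite{los}. The breakdown of axially symmetric solutions was studied in \cite{wong}.

\section{Notation}
We first reduce \eqref{min} to an equation for $f$. The induced metric of $M$ is the orthogonal sum of the metric of the orbits and the metric $g$ of the surface $(t,Y(t,x))$ in $\R^{1+2}$. The Laplacian of the position vector on an orbit is $-\nabla\log V$, regarded as a vector in the $(r,z)$ plane. This is immediate in cases (I) and (III). In case (II), the orbit metric is the round metric multiplied by $r^2$ along the Hopf fibers, and by $r^2+4z^2$ orthogonally to them. The vertical and horizontal parts of the round Laplacian act on $\omega$ by $-1$ and $-2$, and on $\cH(\omega)$ by $0$ and $-8$, which gives the claim.

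Therefore, \eqref{min} says that $\Box_g(t,Y)$ equals the normal component of $\nabla\log V$. Let
$$N=(-z_x,r_x)=(-f_x,1-\kappa f_x).$$
The vector $(Y_t\cdot N,N)$ is normal to the surface, and $-\det g=|Y_x|^2-(Y_t\cdot N)^2$. Taking the scalar product with this normal, we get
\begin{equation}\label{eq}(1-|Y_t|^2)f_{xx}+2(Y_t\cdot Y_x)f_{tx}-|Y_x|^2(f_{tt}-\kappa\lambda''f_x)=\big(|Y_x|^2-(Y_t\cdot N)^2\big)\,N\cdot\nabla\log V(Y).\end{equation}
We always have $|Y_x|^2\geq\frac12$ and $|v|\leq|Y_t|$. When $|Y_t|<1$, equation \eqref{eq} is strictly hyperbolic with respect to both $t$ and $x$.

We write
$$y=\frac{x}{\lambda(t)},\qquad \rho=x+\lambda(t),\qquad \Theta=x\partial_x=y\partial_y,\qquad m=\begin{cases}2&\text{in cases (I), (III)},\\3&\text{in case (II)}.\end{cases}$$
For a compact interval $J$ and $a\in\R$, let $\cS^a(J)$ be the set of functions $h$, smooth on $J\times(0,x_1]$ for some $x_1>0$, such that
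$$|\partial_t^l\Theta^jh|\leq C_{l,j,\epsilon}\,x^{a-\epsilon}\qquad\text{for all }l,j\geq0,\ \epsilon>0.$$
We identify functions which agree for small $x$, and set $\cS^\infty=\bigcap_a\cS^a$. Let $\cB$ be the set of $b\in\cS^0$ for which every $\Theta^jb$ is bounded. Then $\cS^a\cS^{a'}\subset\cS^{a+a'}$, and $\cS^a\subset\cB$ for $a>0$. A smooth function of finitely many elements of $\cB$ belongs to $\cB$, provided their values stay in a compact subset of its domain. All constants may depend on $\lambda$.

\section{Summary of the Proof}
We start from the rescaled soliton $f_0=\lambda F(x/\lambda)$. It solves \eqref{eq} up to terms containing time derivatives. As in \cite{pillai}, we improve the error by solving the linearized equation with the time derivatives of the correction removed. This is an ordinary differential equation in $x$ for each $t$, and we take the solution which is smallest at $x=0$. In particular, the corrections do not change the prescribed scale.

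In \cite{pillai}, this process gives an expansion in powers of the radius divided by time, which has to be matched with a separate expansion for large radius. Our class $\Lambda$ leads to a different situation. By \eqref{adm}, a time derivative of a function of $x/\lambda$ costs only a factor $\lambda^{-\epsilon}$. Since the soliton approaches its cone at a polynomial rate, this factor comes with a positive power of $\lambda/\rho$, and the total cost is at most $x^{-\epsilon}$. Each correction then gains almost one power of $x$, \emph{uniformly up to and beyond the blow-up time}. Summing the corrections gives an ansatz whose error vanishes to infinite order at $x=0$, uniformly in $t$.

It remains to find the outer wave which matches this ansatz. We obtain it by solving \eqref{eq} as an evolution equation in $x$, starting from $x=0$. In that direction, the coefficients of the linearized equation have size $x^{-1}$, so energy estimates lose only a power of $x$, which the error term absorbs. An energy estimate in $t$ would instead have to deal with unstable modes, such as that of the catenoid, which grow at a rate of order $\lambda^{-1}$.

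Finally, we show that the solution is smooth on the axis $x=0$ when $\lambda>0$, and we extend it to large $x$ by finite speed of propagation.

\section{Construction of the Ansatz}
\subsection{The soliton}
Let $\bY=(y+\kappa(1-F),F)$ and $\mathbf N=(-F',1-\kappa F')$. The stationary form of \eqref{eq} is
\begin{equation}\label{static}F''=|\bY'|^2\,\mathbf N\cdot\nabla\log V(\bY).\end{equation}
We write its linearization about a solution $F$ as
\begin{equation}\label{lin}\Theta^2d=a_1(y)\,d+(1+a_2(y))\,\Theta d.\end{equation}
Thus $a_1$ and $a_2$ are $y^2$ and $y$ times the derivatives of the right-hand side of \eqref{static} with respect to $F$ and $F'$. The solitons are known, but we include a proof of the properties that we need.
\begin{lemma}\label{soliton} There is a solution $F\in C^\infty([0,\infty))$ to \eqref{static}, with $F'>0$ for $y>0$, such that
\begin{equation}\label{Fasym}\Theta^j(F-ky)=O(y^{1/2})\quad\text{as }y\to\infty,\qquad j\geq0.\end{equation}
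In case (I), $F(0)=0$, $F'(0)=1$, and $y+1-F\geq1$. In case (II), $F$ is even and $F=y^2+O(y^4)$. In case (III), $F$ is even and $F(0)=1$. The coefficients of \eqref{lin} have limits at $0$ and $\infty$, and the limiting equations have the following characteristic polynomials.
\begin{equation}\label{roots}
\begin{array}{c|c|c}
 & y\to0 & y\to\infty\\ \hline
\mathrm{(I)} & \sigma(\sigma-1) & \sigma(\sigma+n-2)\\
\mathrm{(II)} & (\sigma-2)(\sigma+4) & (\sigma+\frac12)(\sigma+\frac32)\\
\mathrm{(III)} & \sigma(\sigma+p-1) & \sigma^2+(n-2)\sigma+n-1
\end{array}\end{equation}
In particular, all roots have real part at most $m-1$.
\end{lemma}
\begin{proof}
In terms of the arclength $s$ and the tangent angle $\psi$ of the curve $\bY$, equation \eqref{static} reads
\begin{equation}\label{arc} r_s=\cos\psi,\qquad z_s=\sin\psi,\qquad \psi_s=-\sin\psi\,\partial_r\log V+\cos\psi\,\partial_z\log V.\end{equation}
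In case (I), we take the solution starting at $(r,z,\psi)=(1,0,\frac\pi2)$. It satisfies $r^{n-1}\sin\psi=1$ and $0<\psi\leq\frac\pi2$, so $y=r+z-1$ is a global parameter. We have
$$F'=\Big(1+\sqrt{r^{2n-2}-1}\Big)^{-1},\qquad r=y+1-F.$$
Hence $F'=O(y^{1-n})$, and \eqref{Fasym} follows by integrating and differentiating this equation. The right-hand side of \eqref{static} is $-(n-1)|\bY'|^2F'/r$. So $(a_1,a_2)$ tends to $(0,0)$ at $0$ and to $(0,1-n)$ at $\infty$.

In cases (II) and (III), equation \eqref{static} is, respectively,
\begin{equation}\label{explicit}F''=(1+F'^2)\Big(\frac{8F-2yF'}{y^2+4F^2}-\frac{F'}{y}\Big),\qquad F''=(1+F'^2)\Big(\frac qF-\frac{pF'}{y}\Big).\end{equation}
At $y=0$, the pair $(a_1,a_2)$ equals $(8,-3)$, respectively $(0,-p)$. On the cone $F=ky$, it equals $(-\frac34,-3)$, respectively $(1-n,1-n)$. This gives \eqref{roots}, once we know that $F$ approaches the cone.

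Each equation in \eqref{explicit} has a unique even formal solution with the stated normalization. Indeed, the coefficient of $y^j$ is determined by the earlier ones after division by $(j-2)(j+4)$, respectively $j(j+p-1)$. By the Briot--Bouquet theorem, a formal power series solution of an analytic system $yU'=G(y,U)$ converges. We apply this to $U=(F/y,F')$, respectively $U=(F,F')$, and get a local solution. In both cases $F''(0)>0$.

In the open quadrant, $\partial_r\log V$ and $\partial_z\log V$ are positive. So \eqref{arc} keeps $\psi$ in $(0,\frac\pi2)$. Thus $r$ and $z$ increase, and the solution exists for all $s>0$.

Let $\varphi\in(0,\frac\pi2)$ be the polar angle of $\bY$, let $\alpha=\psi-\varphi$, and write $V=|\bY|^{n-1}W(\varphi)$. Denote by a dot the derivative with respect to $\int|\bY|^{-1}ds$, a variable which tends to infinity with $s$. Then
$$\dot\varphi=\sin\alpha,\qquad \dot\alpha=-n\sin\alpha+\frac{W'}{W}\cos\alpha,\qquad (W\cos\alpha)^{\textstyle\cdot}=nW\sin^2\alpha.$$
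In case (III), $W=\cos^p\varphi\sin^q\varphi$, and $W\cos\alpha$ is positive. In case (II), $W=4\cos\varphi-3\cos^3\varphi$, and $W\cos\alpha$ increases from the initial value $1$ to larger values, since $\alpha\neq0$ for small $y>0$.

In both cases, $W\cos\alpha$ therefore eventually exceeds $\max\{W(0),W(\frac\pi2)\}$ by a fixed amount. So $(\varphi,\alpha)$ stays in a compact subset of $(0,\frac\pi2)\times(-\frac\pi2,\frac\pi2)$. By LaSalle's principle, its limit points satisfy $\alpha=0$ and $W'(\varphi)=0$. The only critical point of $W$ in $(0,\frac\pi2)$ is $\arctan k$. Hence $F$ is defined for all $y$, and $(F/y,F')\to(k,k)$.

The pair $(F/y,F')$ solves an autonomous system in $\log y$. The eigenvalues of its linearization at $(k,k)$ are $\sigma-1$, where $\sigma$ is a root in the last column of \eqref{roots}. Their real parts are less than $-1$. So $(F/y-k,F'-k)$ and its $\Theta$ derivatives are $O(y^{-1})$, which gives \eqref{Fasym}.
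\end{proof}

\subsection{The rescaled soliton}
For now, $J=[-\tau,\tau]$ with $\tau\leq\frac12$. The next lemma is where \eqref{adm} enters.
\begin{lemma}\label{symbols} Let $B\in C^\infty([0,\infty))$.
\begin{enumerate}
\item[(a)] Suppose that $\Theta^j(B-B_\infty)=O(y^{-1/2})$ at infinity for all $j$, where $B_\infty$ is a constant. Then $B(x/\lambda)$, extended by $B_\infty$ where $\lambda=0$, belongs to $\cB$.
\item[(b)] Suppose that $\Theta^jB=O(y^{1/2})$ at infinity for all $j$. Then $b=\lambda'B(x/\lambda)$, extended by $0$ where $\lambda=0$, is smooth for $x>0$, and $|\partial_t^l\Theta^jb|\leq C_{l,j,\epsilon}\rho^{1-\epsilon}$. If also $B(0)=0$, then $b\in\cS^1$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $0<\epsilon\leq\frac14$. Where $\lambda>0$, \eqref{adm} gives $\partial_t^l\log\lambda=O(\lambda^{-\epsilon})$ for $l\geq1$. So, for $l\geq1$, $\partial_t^l\Theta^j(B(x/\lambda))$ is a sum of terms $(\Theta^iB)(y)$, $i\geq1$, with coefficients which are $O(\lambda^{-\epsilon})$. We also have $1+y=\rho/\lambda$. The bounds in (a) and (b) follow from
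$$\lambda^{-\epsilon}(1+y)^{-1/2}\leq\rho^{-\epsilon}\leq x^{-\epsilon},\qquad \lambda^{1-\epsilon}(1+y)^{1/2}\leq\rho^{1-\epsilon}.$$
If $B(0)=0$, we use $\lambda^{1-\epsilon}y\leq x^{1-\epsilon}$ for $y\leq1$, and $\rho\leq2x$ for $y\geq1$.

Locally uniformly in $x>0$, all derivatives of $B(x/\lambda)-B_\infty$ in (a), and of $b$ in (b), are $O(\lambda^{1/4})$. By \eqref{adm}, $\lambda$ vanishes to infinite order on its zero set. So the extensions are smooth.
\end{proof}
Let $f_0=\lambda F(x/\lambda)$, extended by $kx$ where $\lambda=0$. The argument just given shows that $f_0$ is smooth for $x>0$. The corresponding curve is $Y_0=\lambda\bY(x/\lambda)$. Define
$$\varpi=\frac{y}{y+1-F}\ \text{ in case (I)},\qquad \varpi=\frac Fy\ \text{ in case (II)},\qquad \varpi=\frac yF\ \text{ in case (III)}.$$
By Lemma \ref{symbols}(a), the functions
\begin{equation}\label{large}\varpi,\qquad \partial_xf_0=F'(y),\qquad x\partial_x^2f_0=yF''(y)\end{equation}
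belong to $\cB$. Since $\partial_tf_0=\lambda'(F-yF')$, Lemma \ref{symbols}(b) shows that the functions
\begin{equation}\label{small}\partial_tf_0,\qquad \lambda',\qquad x\partial_t\partial_xf_0,\qquad x\partial_t^2f_0,\qquad x\lambda''\end{equation}
are $O(\rho^{1/2})$, together with all their $\partial_t$ and $\Theta$ derivatives. We take $\tau$ and $x$ small enough that $|\partial_tY_0|\leq\frac18$.

We now put $f=f_0+h$ and $e=h/x$. In the three cases, $x\nabla\log V(Y)$ is equal to
$$\Big(\frac{(n-1)\varpi}{1-\varpi e},\,0\Big),\qquad \Big(1+\frac{2}{1+4(\varpi+e)^2},\,\frac{8(\varpi+e)}{1+4(\varpi+e)^2}\Big),\qquad \Big(p,\,\frac{q\varpi}{1+\varpi e}\Big).$$
After multiplication by $x(1-|Y_t|^2)^{-1}$, equation \eqref{eq} therefore becomes
\begin{equation}\label{Ndef}\cN(h):=xh_{xx}-\Psi\big(t,x;\,h/x,\,h_x,\,h_t,\,xh_{tx},\,xh_{tt}\big)=0.\end{equation}
Here $\Psi$ is a smooth function of the quantities \eqref{large}, \eqref{small} and of its five displayed arguments. It is defined when the first three of these arguments lie in a fixed neighborhood of zero, and it is affine in the last two.
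\begin{lemma}\label{first} We have $\cN(0)\in\cS^{m-1}$.\end{lemma}
\begin{proof} In this proof, $f=f_0$ and $Y=Y_0$. By \eqref{static} and scaling, $f_{xx}=|Y_x|^2N\cdot\nabla\log V$. We also have $|Y_t|^2|Y_x|^2=(Y_t\cdot Y_x)^2+(Y_t\cdot N)^2$. Inserting these identities into \eqref{eq} gives
$$(1-|Y_t|^2)\,\cN(0)=-\frac{(Y_t\cdot Y_x)^2}{|Y_x|^2}\,xf_{xx}+2(Y_t\cdot Y_x)\,xf_{tx}-x|Y_x|^2(f_{tt}-\kappa\lambda''f_x).$$
We have $Y_t\cdot Y_x=\lambda'(\bY-y\bY')\cdot\bY'$ and $xf_{tx}=-\lambda'y^2F''$. In all three cases, $\bY(0)\cdot\bY'(0)=0$. So both of these functions belong to $\cS^1$ by Lemma \ref{symbols}(b), and the first two terms belong to $\cS^2$. The last term belongs to $\cS^1$ by the same lemma. In case (II), $\kappa=0$ and $F(0)=0$. Then $f_t\in\cS^1$, and the last term belongs to $\cS^2$.
\end{proof}

\subsection{The equation for the small $x$ corrections}
Let $\Psi_1,\Psi_2\in\cB$ be the derivatives of $\Psi$ with respect to $h/x$ and $h_x$, evaluated at $h=0$. We set
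$$Ld=xd_{xx}-\Psi_1\frac dx-\Psi_2d_x.$$
If $h\in\cS^2$ and $d\in\cS^i$, with $i\geq2$, then
\begin{equation}\label{gain}\cN(h+d)-\cN(h)-Ld\in\cS^i.\end{equation}
To see this, we apply the fundamental theorem of calculus to $\Psi$. The functions $d_t$, $xd_{tx}$, $xd_{tt}$ belong to $\cS^i$ and have coefficients in $\cB$. The functions $d/x$, $d_x$ belong to $\cS^{i-1}$, and their coefficients differ from $\Psi_1,\Psi_2$ by elements of $\cS^1$.
\begin{lemma}\label{inverse} If $\tau$ is sufficiently small, the following holds on every compact interval $J'\subset J$. For $i\geq m$, the map $L:\cS^i(J')\to\cS^{i-1}(J')$ is bijective.\end{lemma}
\begin{proof} With $\mathbf d=(d,\Theta d)$, the equation $Ld=e$ is
\begin{equation}\label{sys}\Theta\mathbf d=\mathbf M\mathbf d+\begin{pmatrix}0\\xe\end{pmatrix},\qquad \mathbf M=\begin{pmatrix}0&1\\\Psi_1&1+\Psi_2\end{pmatrix}.\end{equation}
Setting the quantities \eqref{small} equal to zero gives the stationary equation. Hence $\Psi_j=a_j(x/\lambda)+O(\rho^{1/2})$, where $a_j(x/\lambda)$ means $a_j(\infty)$ if $\lambda=0$.

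The coefficient matrix of \eqref{lin} is continuous in $\log y$. By \eqref{roots}, its limits at both ends have eigenvalues with real part at most $m-1$. So the propagator of \eqref{lin} from $y'$ to $y\geq y'$ is bounded by $C(y/y')^{m-3/4}$, and the same holds for the limiting equation at infinity. If $\tau$ and $x_1$ are small, then $\rho$ is small, and Gronwall's inequality bounds the propagator $U$ of \eqref{sys} by
$$|U(t;x,x')|\leq C(x/x')^{m-1/2},\qquad 0<x'\leq x\leq x_1,\quad t\in J.$$
We have
$$\partial_tU(t;x,x')=\int_{x'}^xU(t;x,\xi)\,\partial_t\mathbf M(t,\xi)\,U(t;\xi,x')\,\frac{d\xi}{\xi},$$
and $\mathbf M\in\cS^0$. By induction, $|\partial_t^lU|\leq C_{l,\epsilon}(x')^{-\epsilon}(x/x')^{m-1/2}$.

Given $e\in\cS^{i-1}$, define
$$\mathbf d(t,x)=\int_0^xU(t;x,x')\begin{pmatrix}0\\e(t,x')\end{pmatrix}dx'.$$
Since $i\geq m$, the integral and its time derivatives converge and are $O(x^{i-\epsilon})$. The bounds on the $\Theta$ derivatives follow from \eqref{sys}. This proves surjectivity. If $d\in\cS^m$ and $Ld=0$, then $|\mathbf d(x)|\leq C(x/x')^{m-1/2}(x')^{m-1/4}$. Letting $x'\to0$ gives $d=0$.
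\end{proof}
We fix such a $\tau$ until Section \ref{extension}.

\subsection{Corrections of all orders}
\begin{lemma}\label{formal} There exists $h_\infty\in\cS^m(J)$ with $\cN(h_\infty)\in\cS^\infty(J)$. Moreover, if $J'\subset J$ is a compact interval, and $h,\tilde h\in\cS^m(J')$ satisfy $\cN(h),\cN(\tilde h)\in\cS^\infty(J')$, then $h-\tilde h\in\cS^\infty(J')$.\end{lemma}
\begin{proof} Let $h_0=0$, and define
$$d_i=-L^{-1}\cN(h_i),\qquad h_{i+1}=h_i+d_i.$$
Lemmas \ref{first} and \ref{inverse}, together with \eqref{gain}, show inductively that $\cN(h_i)\in\cS^{m+i-1}$ and $d_i\in\cS^{m+i}$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We choose $\delta_i\downarrow0$ so that
$$|\partial_t^l\Theta^j(\chi(x/\delta_i)d_i)|\leq2^{-i}x^{m+i-1},\qquad l+j\leq i,$$
and set $h_\infty=\sum_i\chi(x/\delta_i)d_i$. Then $h_\infty-h_i\in\cS^{m+i}$ for every $i$. By \eqref{gain}, $\cN(h_\infty)\in\cS^{m+i-1}$ for every $i$.

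For the second statement, suppose that $d=h-\tilde h\in\cS^i$ with $i\geq m$. By \eqref{gain}, $Ld\in\cS^i$. By Lemma \ref{inverse}, there is $d'\in\cS^{i+1}$ with $Ld'=Ld$, and injectivity gives $d=d'$. Induction on $i$ finishes the proof.
\end{proof}
Our ansatz is $f_0+h_\infty$.

\section{Constructing the Exact Solution}
\subsection{Evolution in $x$}
Let $J_1=[-\frac\tau2,\frac\tau2]$.
\begin{lemma}\label{exact} There exist $x_0>0$ and $w\in\cS^\infty(J_1)$ such that $\cN(h_\infty+w)=0$ on $J_1\times(0,x_0]$.\end{lemma}
\begin{proof} Put $\bw=(w_0,w_1,w_2)=(w/x,w_x,w_t)$. Since $\Psi$ is affine in its last two arguments, the equation for $w$ has the form
$$w_{xx}=Pw_{tt}+2Rw_{tx}+\frac Gx,\qquad P=\frac{|Y_x|^2}{1-|Y_t|^2}\geq\frac12,\qquad R=-\frac{Y_t\cdot Y_x}{1-|Y_t|^2}.$$
For small $x$ and $|\bw|$, the coefficients $P,R,G$ are smooth functions of $\bw$ and of finitely many elements of $\cB$. Also, $G(t,x,0)=-\cN(h_\infty)\in\cS^\infty$. We solve the system
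\begin{equation}\label{symhyp}\begin{aligned}\partial_xw_0&=x^{-1}(w_1-w_0),\\ \partial_xw_1&=P\partial_tw_2+2R\partial_tw_1+x^{-1}G,\\ P\partial_xw_2&=P\partial_tw_1,\end{aligned}\end{equation}
which is symmetric hyperbolic with $x$ as the evolution variable.

We first extend the system to all $t\in\R$. Choose a smooth map $\theta:\R\to J$, with compactly supported derivative, which is the identity on $J_1$. Choose $\beta\in C_c^\infty(\R)$ equal to $1$ on $J_1$. We replace $t$ by $\theta(t)$ in the coefficients, and then replace $G$ by
$$\big(G(\theta(t),x,\bw)-G(\theta(t),x,0)\big)+\mathcal E(t,x),\qquad \mathcal E(t,x)=\beta(t)G(\theta(t),x,0).$$
This does not change the system for $t\in J_1$. We use the scale invariant norms
$$\|\bw(x)\|_j=\|t'\mapsto\bw(xt',x)\|_{H^j(\R)}.$$
For all $j$ and $A$, we have $\|\mathcal E(x)\|_j\leq C_{j,A}x^A$.

On a slab $\xi\leq x\leq2\xi$, we rescale $(t,x)=\xi(t',x')$. The factors $x^{-1}$ in \eqref{symhyp} become $(x')^{-1}$, with $1\leq x'\leq2$. By the definition of $\cB$, all derivatives of the coefficients with respect to $(t',x',\bw)$ are bounded independently of $\xi$. When $\mathcal E=0$, the zero function is a solution.

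The standard existence theorem and tame energy estimates for quasilinear symmetric hyperbolic systems (\cite{kato}, \cite[Chapter 2]{majda}) thus give $\delta>0$ and constants $K_j\geq1$, all independent of $\xi$, with the following property. If $\bw(\xi)\in H^\infty(\R)$ and
\begin{equation}\label{smallness}\|\bw(\xi)\|_2+\sup_{[\xi,2\xi]}\|\mathcal E\|_2\leq\delta,\end{equation}
then a smooth solution exists on the whole slab, and
\begin{equation}\label{slab}\sup_{[\xi,2\xi]}\|\bw\|_j\leq K_j\Big(\|\bw(\xi)\|_j+\sup_{[\xi,2\xi]}\|\mathcal E\|_j\Big),\qquad j\geq2.\end{equation}

Let $\xi_i=2^{-i}x_0$, and let $\bw^{(I)}$ be the solution with zero data at $x=\xi_I$. Suppose that $2^A\geq2K_j$. As long as \eqref{smallness} holds on the preceding slabs, iterating \eqref{slab} gives
\begin{equation}\label{flat}\sup_{[\xi_i,2\xi_i]}\|\bw^{(I)}\|_j\leq\sum_{i'=i}^IK_j^{\,i'-i+1}C_{j,A}(2\xi_{i'})^A\leq2K_jC_{j,A}(2\xi_i)^A,\qquad 1\leq i\leq I.\end{equation}
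We apply this first with $j=2$ and one fixed $A$. If $x_0$ is small, independently of $I$, then \eqref{smallness} holds on every slab by induction. So $\bw^{(I)}$ exists on $[\xi_I,x_0]$, and \eqref{flat} holds there for every $j$ and all large $A$.

Sobolev embedding and \eqref{symhyp} now bound every derivative of $\bw^{(I)}$ by every power of $x$, uniformly in $I$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty_{\rm loc}$ to a solution $\bw$ of \eqref{symhyp} whose components belong to $\cS^\infty$.

Finally, let $w=xw_0$. The first equation in \eqref{symhyp} gives $w_x=w_1$. The third gives $\partial_x(w_2-w_t)=0$, so $w_2=w_t$, since both tend to zero with $x$. The second equation is then the equation for $w$.
\end{proof}
We set $h=h_\infty+w\in\cS^m(J_1)$ and $f=f_0+h$. After decreasing $x_0$, we have $|Y_t|\leq\frac14$ on $J_1\times(0,x_0]$. We also have $r\geq c\rho$ there in case (I), and $z\geq c\rho$ in case (III), since $Y_0$ satisfies these bounds and $h=O(x^{3/2})$.

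\subsection{Regularity on the axis}
\begin{lemma}\label{axis} Let $J'\subset J_1$ be a compact interval on which $\lambda>0$. Then $f$ is smooth on $J'\times[0,x_0]$, and $M$ is a smooth solution to \eqref{min} near $x=0$. As $x\to0$, we have $f=x+O(x^2)$ in case (I), $f=\lambda^{-1}x^2+O(x^4)$ in case (II), and $f=\lambda+O(x^2)$ in case (III).\end{lemma}
\begin{proof} We first find a formal solution $\sum_jc_j(t)x^j$ to \eqref{eq}, with smooth coefficients and the stated leading terms. In case (I), $r=\lambda>0$ at $x=0$, and the coefficient of $f_{xx}$ there is $1-\lambda'^2>0$. So the values $c_0=0$, $c_1=1$ determine all the other coefficients.

In cases (II) and (III), we look for an even series, and both sides of \eqref{eq} are then even series. The coefficient of $x^{j-2}$ in their difference is
$$(j-2)(j+4)c_j\quad\text{in case (II)},\qquad (1-\lambda'^2)\,j(j+p-1)c_j\quad\text{in case (III)},$$
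plus an expression in the earlier coefficients and their time derivatives. In case (II), this expression vanishes for $j=2$. So we can choose $c_2=\lambda^{-1}$, respectively $c_0=\lambda$, and solve for the remaining coefficients.

By Borel's theorem, there is a smooth function $\tilde f$ with this Taylor series, and we take it to be even in cases (II) and (III). It has the same leading terms as $f_0$. Hence $\tilde h=\tilde f-f_0\in\cS^m(J')$, and $\cN(\tilde h)\in\cS^\infty(J')$. By Lemma \ref{formal}, $f-\tilde f\in\cS^\infty(J')$. So $f$ is smooth up to $x=0$, with the same Taylor series as $\tilde f$.

In cases (II) and (III), it follows from Whitney's theorem on even functions that $f$ is a smooth function of $(t,x^2)$. In case (III), $M$ is parametrized by $(t,\xi,f(t,|\xi|)\omega')$, with $\xi\in\R^{p+1}$, and is smooth. In case (II), $M$ is the graph of
\begin{equation}\label{udef}u(t,\xi)=\frac{f(t,|\xi|)}{|\xi|^2}\,\cH(\xi),\end{equation}
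which is smooth because $\cH$ is a quadratic polynomial.

In case (I), we have $z=0$, $z_x=1$, and $r_x=0$ at $x=0$. So the surface is locally a graph $r=r(t,z)$, $z\geq0$, with $r(t,0)=\lambda$ and $r_z(t,0)=0$. The equation for $r(t,z)$ is invariant under $z\mapsto-z$, and the line $z=0$ is not characteristic. The Cauchy data therefore determine the Taylor series in $z$, and this series is even. Thus the union with the mirror image is smooth. In all cases, \eqref{min} holds at $x=0$ by continuity.
\end{proof}

\subsection{Extension to large $x$}\label{extension}
At $t=0$, we have $f=kx+h$ and $f_t=h_t$. With $\chi=\chi(x/x_0)$, we define Cauchy data for all $x>0$ by $\partial_t\hat f(0,x)=\chi h_t(0,x)$ and
$$\hat f(0,x)=\begin{cases}\chi h(0,x)+(1-\chi)x_0^2&\text{in case (I)},\\ \chi\,(kx+h(0,x))&\text{in case (II)},\\ kx+\chi h(0,x)&\text{in case (III)}.\end{cases}$$
These data agree with those of $f$ for $x\leq x_0/2$. For $x\geq x_0$, they agree with those of the solutions $x_0^2$, $0$, and $kx$ to \eqref{eq}, respectively. If $x_0$ is small, they satisfy $|Y_t|\leq\frac14$. They also satisfy $|\hat f_x|\leq\frac14$ and $r>0$ in case (I), and $z>0$ in case (III).

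On $x\geq x_0/8$, \eqref{eq} is a smooth quasilinear wave equation near these data, and its characteristic speeds are bounded. We apply local existence, uniqueness, and finite speed of propagation. After decreasing $\tau$, we obtain a smooth solution $\hat f$ on $[-\tau,\tau]\times[x_0/4,\infty)$, with $|Y_t|\leq\frac12$. It equals $f$ for $x_0/4\leq x\leq x_0/3$, and it equals the stationary solution above for $x\geq2x_0$. We may also assume that $|\hat f_x|\leq\frac12$ and $r>0$ in case (I), and that $z>0$ in case (III).

We redefine $f$ to be $\hat f$ for $x\geq x_0/3$, and replace $x_0$ by $x_0/3$.

\subsection{Decomposition of the solution as in Theorem \ref{main}}
Statements (a) and (b) of Theorem \ref{main} follow from Lemmas \ref{exact} and \ref{axis}, and Section \ref{extension}. Statement (c) holds because $h\in\cS^m\subset\cS^2$.

From \eqref{decomp}, we get
$$|\lambda^{-1}f(t,\lambda y)-F(y)|\leq C\lambda^{1/2}y^{3/2},\qquad |f_x(t,\lambda y)-F'(y)|\leq C(\lambda y)^{1/2},\qquad \lambda y\leq x_0.$$
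Since also $|Y|\geq cx$, this proves the convergence in (d).

In cases (I) and (III), the orbit $x=0$ is a round sphere of radius $\lambda(t)$, along which the normal to $M_t$ is radial. So $M_t$ has a principal curvature of absolute value $\lambda(t)^{-1}$ there. In case (II), Lemma \ref{axis} and \eqref{udef} give
\begin{equation}\label{uaxis}u(t,\xi)=\big(\lambda(t)^{-1}+O(|\xi|^2)\big)\cH(\xi),\end{equation}
so $\nabla u(t,0)=0$ and $\nabla^2u(t,0)=\lambda(t)^{-1}\nabla^2\cH$. This finishes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{membrane}] We use case (I) with $n=2$. The region $x\geq x_0$ contributes a bounded amount to $\int|\II|^2$. For $x\leq x_0$, $r$ is comparable to $\rho$, and the principal curvatures are bounded by $C|f_{xx}|$ and $C|f_x|/r$. The formula for $F'$ in the proof of Lemma \ref{soliton}, together with \eqref{decomp}, gives
$$|f_{xx}|+\frac{|f_x|}{r}\leq C\Big(\frac{\lambda}{\rho^2}+x^{-1/4}\Big).$$
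Therefore, the contribution of this region is at most
$$C\int_0^{x_0}\Big(\frac{\lambda^2}{\rho^4}+x^{-1/2}\Big)\rho\,dx\leq C.$$
Now suppose that $\lambda=0$ for $t\geq0$. On $[0,\tau]$, we have $f_0=0$ and $\cN(0)=0$. Lemma \ref{formal}, with $\tilde h=0$, gives $f\in\cS^\infty([0,\tau])$. For $x_0$ small, $r_x=1-f_x\geq\frac12$ everywhere. So $z$ is a smooth function of $(t,r)$ which vanishes to infinite order at $r=0$. It defines a smooth solution to \eqref{graph} on $[0,\tau]\times\R^2$, and so does $-z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lip}] We use case (II), and define $u$ by \eqref{udef}. It is smooth for $t<0$ and supported in a fixed ball. We have
$$|\nabla u|\leq C\Big(|f_x|+\frac{|f|}{x}\Big),\qquad |\partial_t^lu|=|\partial_t^lf|,\qquad |\partial_tu|=|Y_t|\leq\tfrac12.$$
The functions $F'$ and $F/y$ are bounded, so \eqref{decomp} bounds $\nabla u$. Lemma \ref{symbols}(b) and \eqref{decomp} bound every $\partial_t^lf$. The formula for $\nabla^2u(t,0)$ follows from \eqref{uaxis}.
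\end{proof}

\end{document}
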